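\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{rem}[Thm]{Remark}
\newtheorem{rems}[Thm]{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Irreducible and Dense Actions]{Irreducible and Dense Actions of Linear Groups}
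\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated linear group which is not virtually solvable has a free
probability preserving action with irreducible Koopman representation if and only if it is ICC.
This settles the existence form of a problem of Vershik for these groups. We also determine which
acylindrically hyperbolic groups, and which finitely generated torsion-free linear groups in
characteristic zero, embed densely in $\Aut(X,\mu)$ or, with trivial center, in the unitary group
of Hilbert space. In particular, $SL_3(\Z)$ embeds densely in both.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns two existence problems for actions and representations of a countable group
$\Gamma$. By an {\em action} we mean a measure preserving action on a standard nonatomic probability
space $(X,\mu)$, and $\kappa$ denotes the Koopman representation on $L^2(X,\mu)$. The group
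$\Aut(X,\mu)$ carries the weak topology, and $U(\ell^2)$ the strong operator topology.

\begin{Def}
An action of $\Gamma$ is {\em irreducible} if $\kappa$ is irreducible on the space $L^2_0(X,\mu)$ of
functions of mean zero. It is {\em dense} if the image of $\Gamma$ is dense in $\Aut(X,\mu)$.
\end{Def}

Vershik \cite[Problem 4]{Vershik} asked when an action is irreducible, and observed that examples
are rare; see also \cite{Glasner,DG}. We consider the existence form of his problem: which groups
have a faithful irreducible action? Much of the later work, such as \cite{DG,DD}, treats
quasi-invariant measures. With an invariant measure, the basic fact is that $\Aut(X,\mu)$ itself
acts irreducibly on $L^2_0(X,\mu)$ \cite{Glasner}. Hence every dense action is irreducible.

This leads to the second problem, that of describing the countable dense subgroups of a given Polish
group \cite[Introduction]{FLMM}. For the infinite symmetric group these are the highly transitive
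groups, and Hull and Osin \cite{HO} showed that they include all countable acylindrically hyperbolic
groups without nontrivial finite normal subgroups. For $\Aut(X,\mu)$ the standard examples are free
groups \cite{Prasad}, certain locally finite groups, and dense subgroups of ergodic full groups
(cf.\ \cite{Kechris}).

None of these sources reaches a group such as $SL_3(\Z)$. This group has property (T), its faithful
ergodic actions are free \cite{SZ}, and by \cite{Bekka} it is not dense in the unitary group of any
II$_1$ factor. To our knowledge, neither an irreducible action of a higher rank lattice nor a dense
embedding of such a lattice in $U(\ell^2)$ has appeared in the literature.

Recall that $\Gamma$ is {\em ICC} if all its nontrivial conjugacy classes are infinite. Our first
result is:

\begin{Thm}\label{ThmA}
Let $\Gamma$ be a finitely generated linear group, over any field, which is not virtually solvable.
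More generally, let $\Gamma$ be a countable group with such a quotient. Then $\Gamma$ has a faithful
irreducible action if and only if it is ICC. In this case the action can be taken to be free.
\end{Thm}

Thus $PSp_4(\Z)$, $\Z^3\rtimes SL_3(\Z)$, and $F_2\times G$ for every countable ICC group $G$ all
have free irreducible actions.

Density is more restrictive. A group $\Gamma$ is {\em mixed identity free} if no nontrivial element
of $\Gamma*\langle x\rangle$ becomes trivial under every substitution $x\mapsto t\in\Gamma$.

\begin{Thm}\label{ThmB}
Let $\Gamma\neq1$ be a countable group which is
\begin{enumerate}
\item[(a)] acylindrically hyperbolic, or
\item[(b)] finitely generated, torsion-free and linear in characteristic zero, or
\item[(c)] finitely generated and Zariski dense in a complex adjoint simple group of type $A$, $D$
or $E$.
\end{enumerate}
Then the following are equivalent, and in case {\rm(c)} they always hold:
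\begin{enumerate}
\item[(1)] No subgroup of finite index in $\Gamma$ has two nontrivial normal subgroups, distinct or
not, which commute.
\item[(2)] $\Gamma$ is mixed identity free.
\item[(3)] $\Gamma$ is isomorphic to a dense subgroup of $\Aut(X,\mu)$.
\item[(4)] $\Gamma$ has a free dense action.
\item[(5)] $\Gamma$ has trivial center and is isomorphic to a dense subgroup of $U(\ell^2)$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{CorC}
The groups $PSL_n(\Z)$, $n\geq2$, and all torsion-free lattices in connected noncompact simple Lie
groups with trivial center, embed densely in $\Aut(X,\mu)$ and in $U(\ell^2)$.
\end{Cor}

We do not solve either problem for arbitrary countable groups. The main new step is a pair of gluing
lemmas, \ref{GlueU} and \ref{GlueP}. They modify a positive definite function, or a stationary process,
so that a suitably chosen group element acts in a prescribed way on a given finite part, while that
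part is left unchanged. No splitting of the group is needed. In the last section we prove the
necessity statements and show that dense embeddability does not pass to finite extensions.

\section{Outline of the Proof}\label{Outline}

The actions will be shifts on $\Omega=\{0,1\}^{\Gamma\times L}$, with $L$ countable. Here $\Gamma$ acts
on $\Gamma\times L$ by left multiplication, $(gx)(i)=x(g^{-1}i)$, and $(gf)(x)=f(g^{-1}x)$.
Let $\mu$ be an invariant probability measure, $W\subseteq\Gamma\times L$ a finite set, and $A$ an
event depending on (the coordinates in) $W$. A {\em kernel on $(A,W)$} is a function
$\psi:\Omega\times\Omega\to[-1,\infty)$ which depends on $W$ in each variable, vanishes outside
$A\times A$, and satisfies
$$\int\psi(x,z)\,d\mu(z)=\int\psi(z,x)\,d\mu(z)=0\qquad(x\in\Omega).$$
Write $\Psi$ for the integral operator with kernel $\psi$, and $P$ for the projection onto the constants.

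We will construct $\mu$, a tower $W_0\subseteq W_1\subseteq\cdots$ of finite sets with union
$\Gamma\times L$, and finite families $\cA_n$ of disjoint events of positive measure depending on
$W_n$, such that:
\begin{enumerate}
\item[(i)] The action on $(\Omega,\mu)$ is free.
\item[(ii)] Each $A\in\cA_n$ is independent of the coordinates in $W_{n-1}$, and
$\mu(\bigcup\cA_n)>1-2^{-n}$.
\item[(iii)] If $A\in\cA_n$ and $\psi$ is a kernel on $(A,W_n)$, then $P+\Psi$ lies in the weak
operator closure of $\kappa(\Gamma)$.
\end{enumerate}
For Theorem \ref{ThmB} we will also arrange:
\begin{enumerate}
\item[(iii$'$)] Statement (iii) holds with $A=\Omega$ as well.
\end{enumerate}
Since $\Gamma$ is infinite, (i) implies that $\mu$ is nonatomic.

To see that (ii) and (iii) give irreducibility, let $T$ be a self-adjoint operator commuting with
$\kappa(\Gamma)$. For $A\in\cA_n$, let $E(A)$ be the space of real functions of mean zero which depend
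on $W_n$ and vanish outside $A$. If $v,w\in E(A)$, then $\theta v(x)w(y)$ is a kernel for all small
$\theta\geq0$. By (iii), $T$ commutes with the operator $\langle\cdot,w\rangle v$. So $T$ acts as a
scalar $c_A$ on $E(A)$. If $v\in E(A)$ has nonzero norm and $A'\in\cA_m$ with $m>n$, then by (ii)
$$v1_{A'}\in E(A'),\qquad\langle v,v1_{A'}\rangle=\mu(A')\|v\|^2\neq0 .$$
Hence $c_A=c_{A'}$, and $T$ acts by one scalar $c$ on all the spaces $E(A)$. If $f$ is real, has mean
zero and depends on $W_{n-1}$, then $f1_A\in E(A)$ for $A\in\cA_n$. Summing over $A$ and letting
$n\to\infty$ gives $Tf=cf$. Thus $T=c$ on $L^2_0$.

Now assume (iii$'$). Let $U$ be the Koopman operator of any automorphism of $(\Omega,\mu)$, and $E_n$
the conditional expectation given the coordinates in $W_n$. Then $E_nUE_n=P+\Psi$ for a kernel $\psi$
on $(\Omega,W_n)$; we put $\psi=0$ when either variable lies in a null atom. Since $E_nUE_n\to U$, the
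operator $U$ lies in the weak closure of $\kappa(\Gamma)$. So the action is dense.

For the unitary group we will construct a representation $\pi$ on a Hilbert space $\cH$, and a tower
$\cH_1\subseteq\cH_2\subseteq\cdots$ of finite-dimensional subspaces with dense union, such that:
\begin{enumerate}
\item[(iv)] $\pi$ is faithful and $\dim\cH_n\geq n$.
\item[(v)] For each unitary $u$ of $\cH_n$ there is a $t\in\Gamma$ with
$\|\pi(t)|_{\cH_n}-u\|<2^{-n}$.
\end{enumerate}
Given a unitary $U$ of $\cH$ and $m$, the restriction $U|_{\cH_m}$ is a norm limit of isometries
$\cH_m\to\cH_n$, and these extend to unitaries of $\cH_n$. So (v) makes $\pi(\Gamma)$ dense.
(Realizing finite nets of operators along a tower of finite-dimensional spaces is the device used to
obtain irreducibility in \cite[Section 2]{BK}.)

Section \ref{Thin} introduces the property of $\Gamma$ that we need, Section \ref{Towers} builds the
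towers from it, and Sections \ref{Linear} and \ref{Hyp} verify it.

\section{Thin Structures}\label{Thin}

Fix a symmetric set $\Delta\subseteq\Gamma\setminus\{1\}$ of ``exceptional'' elements. Let
$S\subseteq\Gamma$ be symmetric with $1\in S$, and let $t\in\Gamma$. A {\em word} is a formal expression
$$s_0t^{\eps_1}s_1\cdots t^{\eps_n}s_n\qquad(n\geq1,\ \eps_i=\pm1,\ s_i\in S)$$
such that, for $0<i<n$, we have $s_i\notin\Delta$, and $s_i\neq1$ if $\eps_{i+1}=-\eps_i$. Its
{\em value} is the product in $\Gamma$. Let $S[t]$ be the union of $S$ and the set of values of words.
It is symmetric.

\begin{Def}
The element $t$ is {\em free over $S$} if
\begin{enumerate}
\item[(F1)] no word has its value in $\Delta\cup\{1\}$;
\item[(F2)] each element of $\Gamma$ is the value of only finitely many words;
\item[(F3)] the only word with value $t$ is $1\cdot t\cdot1$.
\end{enumerate}
A {\em thin structure} on $\Gamma$ consists of $\Delta$ and a family of subsets, called {\em thin},
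with the following properties. The family contains the finite sets, and is closed under subsets,
finite unions, inversion, and left and right translations. Each thin set has finite intersection with
$\Delta$. For each thin symmetric $S\ni1$ there is a $t$, free over $S$, with $S[t]$ thin.
The structure is {\em strict} if $\Delta=\emptyset$.
\end{Def}

\begin{rems}\label{Rems}
(i) By (F1), no word with $s_n=1$ has its value in $S$. In particular $t^k\notin S$ for $k\neq0$, so
a group with a thin structure is infinite.

\smallskip\noindent
(ii) If $\Delta=\emptyset$, then (F1) implies (F3). For if a word has value $t$, appending $t^{-1}$
cannot produce a word, so $\eps_n=1$ and $s_n=1$. After cancelling, (F1) forces $n=1$ and $s_0=1$.
Also, (F1) for finite sets $S$ shows that a group with a strict thin structure is mixed identity free.

\smallskip\noindent
(iii) We will use words through the following picture. Let $t$ be free over $S$, and let $T$ be symmetric
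with $1\in T\subseteq S$. Regard each $g\in\Gamma$ as an {\em edge} with two {\em ends} $(g,+)$ and
$(g,-)$, at the positions $o(g,+)=g$ and $o(g,-)=gt$. Write $\bar e$ for the end opposite to $e$. Call
two ends $e,f$ {\em adjacent} if $e\neq f$ and $o(e)^{-1}o(f)\in T\setminus\Delta$. A {\em path} is a
sequence of ends $e_1,\dots,e_n$, $n\geq1$, with $\bar e_i$ adjacent to $e_{i+1}$. Its reverse
$\bar e_n,\dots,\bar e_1$ is again a path. The path {\em joins $g$ to $h$} if
$$s_0=g^{-1}o(e_1)\in S\quad\mbox{and}\quad s_n=o(\bar e_n)^{-1}h\in S .$$
These two elements, the signs $\eps_i$ of the $e_i$, and the elements
$s_i=o(\bar e_i)^{-1}o(e_{i+1})$ form a word with value $g^{-1}h$. (If $s_i=1$ and
$\eps_{i+1}=-\eps_i$, we would have $e_{i+1}=\bar e_i$.) This word and $g$ determine the path. Hence:
\begin{enumerate}
\item[(P1)] Only finitely many paths join $g$ to $h$. There are none if
$g^{-1}h\in\Delta\cup\{1\}$ or $g^{-1}h\notin S[t]$.
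\item[(P2)] The only path joining $1$ to $t$ is $(1,+)$.
\item[(P3)] No end occurs twice in a path, since a part of the path would then join a point to itself.
\end{enumerate}
\end{rems}

The existence statements of the introduction all come from the next result, which is proved in the
following section.

\begin{Thm}\label{General}
A countable group with a thin structure has a free irreducible action. If the structure is strict, the
group has a free dense action and embeds densely in $U(\ell^2)$.
\end{Thm}

\section{Constructing the Towers}\label{Towers}

We begin with the unitary case. The function $\varphi'$ below is a sum over paths, as in the
constructions for free products in \cite{Bozejko}. In our situation its positivity is the issue, and we
obtain it from a determinant identity of Ihara--Bass type (cf.\ \cite{Bass}).

\begin{Lem}\label{GlueU}
Suppose $\Gamma$ has a strict thin structure. Let $\varphi$ be a positive definite function with thin
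support and $\varphi(1)=1$, with GNS triple $(\pi,\cH,\xi)$. Let $F\ni1$ be finite, and let $u$ be a
unitary of $E=\operatorname{span}\pi(F)\xi$. Then there are $t\in\Gamma$ and a positive definite
function $\varphi'$ with thin support such that
$$\varphi'(h^{-1}f)=\varphi(h^{-1}f),\qquad
\varphi'(h^{-1}tf)=\langle u\pi(f)\xi,\pi(h)\xi\rangle\qquad(f,h\in F).$$
\end{Lem}

\begin{proof}
Put $S=T=F(\supp\varphi)F^{-1}$, so that $\pi(g)E\perp E$ for $g\notin S$. Take $t$ free over $S$ with
$S[t]$ thin. For each end $e$ define an isometry $J_e$ of $E$ onto $\pi(o(e))E$ by
$$J_{(g,+)}=\pi(g)u,\qquad J_{(g,-)}=\pi(gt)|_E .$$

Let $D$ be a finite set of edges. Form $\bigoplus_eE$ over the ends of $D$, let $\sigma$ be the symmetry
exchanging the summands $e$ and $\bar e$, and let $J:\bigoplus_eE\to\cH$ have components $J_e$. Then
$J^*J=1+M$, where the $(e,f)$ entry of $M$ vanishes unless $e$ and $f$ are adjacent. By (P3),
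$\sigma M$ is nilpotent. For $0\leq r\leq1$ set
$$K_r=1+rJ(1-r\sigma M)^{-1}\sigma J^*=1+\sum_{n\geq0}r^{n+1}J(\sigma M)^n\sigma J^* .$$
These operators are self-adjoint, continuous in $r$, and equal to $1$ on the orthogonal complement of
the range of $J$. Since $\det(1-r\sigma M)=1$,
$$\det K_r=\det\bigl(1+r(1-r\sigma M)^{-1}\sigma(1+M)\bigr)=\det(1+r\sigma)=(1-r^2)^{|D|\dim E}.$$
So no eigenvalue vanishes for $r<1$. As $K_0=1$, it follows that $K_1\geq0$.

Let $x\in\pi(g)E$ and $y\in\pi(h)E$. By (P1), for all large $D$ the number $\langle K_1x,y\rangle$ equals
$$\beta(x,y)=\langle x,y\rangle+
\sum\langle J_{\bar e_n}J_{e_n}^*\cdots J_{\bar e_1}J_{e_1}^*x,y\rangle ,$$
where the sum is over the paths joining $g$ to $h$. Thus $\beta$ is a well-defined positive
semidefinite form on the span of $\pi(\Gamma)E$, and it is $\Gamma$-invariant. Put
$\varphi'(g)=\beta(\pi(g)\xi,\xi)$. By (P1), $\varphi'$ is supported in $S[t]$, and $\beta$ is the
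original inner product on $E$. Finally, if $x,y\in E$, then (P2) and $t\notin S$ give
$$\beta(\pi(t)x,y)=\langle J_{(1,+)}J_{(1,-)}^*\pi(t)x,y\rangle=\langle ux,y\rangle .\qedhere$$
\end{proof}

Any positive definite function which agrees with $\varphi'$ on $F^{-1}F\cup F^{-1}tF$ has a GNS space
containing $E$, on which $t$ acts as $u$.

We now build the unitary tower. Enumerate $\Gamma\setminus\{1\}$ as $g_1,g_2,\dots$ and start with
$\varphi=\delta_1$. At each moment the values on some finite set are {\em frozen}. They are preserved
by always including that set in $F$. At stage $n$, take $t$ free over
$\supp\varphi\cup\{g_n^{\pm1}\}$. By \ref{Rems}(i), the vectors $\pi(t^k)\xi$ are orthonormal and
$\pi(g_nt)\xi\perp\pi(t)\xi$. With $F_0=\emptyset$, put
$$F_n=F_{n-1}\cup\{1,g_n,g_nt,t,\dots,t^n\},\qquad\cH_n=\operatorname{span}\pi(F_n)\xi ,$$
and freeze $F_n^{-1}F_n$. Choose a finite $2^{-n-1}$-net of unitaries of $\cH_n$. Apply Lemma
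\ref{GlueU} to each of them in turn, extended by the identity on $E\ominus\cH_n$, each time freezing
$F^{-1}F\cup F^{-1}tF$. The functions obtained are eventually constant at each point. The GNS
representation of their limit satisfies (iv) and (v).

\medskip

For measures we need a substitute for thin support. From now on the thin structure need not be strict.

\begin{Def}
Let $L$ be finite and $I=\Gamma\times L$. A {\em thin process} is an invariant probability measure
$\mu$ on $\{0,1\}^I$, together with a monotone equivariant assignment of a set $N(Q)$,
$Q\subseteq N(Q)\subseteq I$, to each finite $Q\subseteq I$, with $N(\emptyset)=\emptyset$, such that:
\begin{enumerate}
\item[(N1)] The coordinates in $Q$ are independent of the coordinates outside $N(Q)$.
\item[(N2)] There is a thin set $R$ such that each $N(Q)$ lies in $FR\times L$ for some finite
$F\subseteq\Gamma$.
\end{enumerate}
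For such a process, the set
$$T(Q)=\{g:N(Q)\cap gQ\neq\emptyset\ \mbox{ or }\ gN(Q)\cap Q\neq\emptyset\}$$
is thin and symmetric. If $A$ is an event depending on a nonempty finite set $W$, we call $(A,W)$
{\em admissible} if $A\cap sA=\emptyset$ for all $s\in T(W)\cap\Delta$.
\end{Def}

The next proof uses an expansion in which a configuration with a loose end contributes nothing, as in
the loop series of \cite{CC}.

\begin{Lem}\label{GlueP}
Let $(\mu,N)$ be a thin process, $\psi$ a kernel on an admissible pair $(A,W)$, and $W'\supseteq W$ a
finite subset of $I$. Then there are $t\in\Gamma$ and a thin process $(\mu',N')$ on the same space,
with associated sets $T'(Q)$, such that:
\begin{enumerate}
\item[(a)] For all functions $f,h$ depending on $W'$,
$$\int f\cdot(th)\,d\mu'=\iint f(x)h(y)\bigl(1+\psi(x,y)\bigr)\,d\mu(x)\,d\mu(y).$$
In particular $\mu'$ and $\mu$ have the same marginal on $W'$.
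\item[(b)] $T'(Q)\cap\Delta\subseteq T(Q)$ for all $Q\subseteq W'$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume $W'\supseteq\{1\}\times L$. For a finite $Q\subseteq I$, write $F_Q$ for its projection
to $\Gamma$. Let $S$ be a thin symmetric set containing $T(W')$, $R$ and $RF_W^{-1}$, and put $T=T(W)$.
Take $t$ free over $S$ with $S[t]$ thin.

The {\em window} of an end $e$ is $o(e)W$. We say that $e$ {\em touches} $Q$ if $o(e)N(W)$ meets $Q$.
A path $e_1,\dots,e_n$ {\em runs from $Q$ to $Q'$} if $e_1$ touches $Q$ and $\bar e_n$ touches $Q'$. If
$e$ touches $gW'$, then $g^{-1}o(e)\in T(W')\subseteq S$. So a path running from $gW'$ to $hW'$ joins
$g$ to $h$. Let $\cE(Q)$ be the set of edges on paths running from $Q$ to $Q$. Since
$Q\subseteq F_QW'$, this set is finite by (P1).

\smallskip\noindent{\em The measure.}
Put $\psi_g(x)=\psi(g^{-1}x,(gt)^{-1}x)$. This function depends on the two windows of the edge $g$. Let
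$f$ depend on $Q$, and let $D$ be a finite set of edges. We claim that
\begin{equation}\label{vanish}
\int f\prod_{g\in D}\psi_g\,d\mu=0\qquad\mbox{unless }D\subseteq\cE(Q).
\end{equation}
Suppose the integral is not zero. The integrand vanishes outside $o(e)A$ for every end $e$ of $D$. By
admissibility, no two ends $e,e'$ of $D$ have $o(e)^{-1}o(e')\in T\cap\Delta$. Suppose some end $e$ of
$D$ neither touches $Q$ nor is adjacent to another end of $D$. Then $o(e)N(W)$ misses $Q$ and the
windows of all the other ends of $D$. By (N1) we may integrate first over the window of $e$, and this
gives zero because $\psi$ is a kernel. So every end of $D$ touches $Q$ or is adjacent to another end
of $D$. Starting from any edge of $D$, we can therefore prolong a path inside $D$ in each direction
until it touches $Q$. The prolongation stops by (P3). This proves (\ref{vanish}).

Expanding the product, we find for every finite $D\supseteq\cE(Q)$ that
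\begin{equation}\label{measure}
\int f\prod_{g\in D}(1+\psi_g)\,d\mu=\int f\prod_{g\in\cE(Q)}(1+\psi_g)\,d\mu .
\end{equation}
The densities are nonnegative, and the case $Q=\emptyset$ shows that they have integral $1$. Hence the
measures $\prod_{g\in D}(1+\psi_g)\,\mu$ converge, as $D$ increases, to a probability measure $\mu'$,
and $\int f\,d\mu'$ is given by (\ref{measure}). It is invariant because $\cE(gQ)=g\cE(Q)$.

By (P1) and (P2), $\cE(W'\cup tW')$ consists of the single edge $1$. Since $t\notin S$, the coordinates
in $W'$ and in $tW'$ are independent under $\mu$. So (\ref{measure}) gives (a).

\smallskip\noindent{\em The sets $N'(Q)$.}
Let $\hat Q$ be the union of $Q$ and the windows of the edges in $\cE(Q)$. Let $N'(Q)$ be the union of
$N(\hat Q)$ and the sets $o(\bar e_n)N(W)$, over all paths $e_1,\dots,e_n$ such that
\begin{equation}\label{start}
e_1\mbox{ touches }Q,\quad\mbox{or}\quad o(e_1)W\mbox{ meets }N(\hat Q).
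\end{equation}
This assignment is monotone and equivariant.

For (N1), let $Q'$ be finite and disjoint from $N'(Q)$. No path runs from $Q$ to $Q'$, so
$\cE(Q\cup Q')=\cE(Q)\cup\cE(Q')$. Each end of an edge in $\cE(Q')$ is the first term of a path with
$\bar e_n$ touching $Q'$, so its window misses $N(\hat Q)$. Thus $\widehat{Q'}$ misses $N(\hat Q)$,
and in particular $\cE(Q)$ and $\cE(Q')$ are disjoint. If $f$ depends on $Q$ and $f'$ on $Q'$, then
(\ref{measure}) and (N1) for $\mu$ give $\int ff'\,d\mu'=\int f\,d\mu'\int f'\,d\mu'$.

For (N2), choose a finite $F\supseteq F_Q$ with $N(\hat Q)\subseteq FR\times L$. Either alternative in
(\ref{start}) gives $o(e_1)\in FS$. If $(h,l)\in o(\bar e_n)N(W)$, then $\bar e_n$ touches $hW'$, so
the path joins an element of $F$ to $h$. Hence $N'(Q)\subseteq F\,S[t]\times L$.

Finally let $Q\subseteq W'$. By (P1), $\cE(Q)=\emptyset$, so $\hat Q=Q$ and (\ref{start}) implies
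$o(e_1)\in T(W')$. If $gQ$ meets $N'(Q)$ but not $N(Q)$, then some path joins $1$ to $g$, and
$g\notin\Delta$ by (P1). Since $\Delta$ is symmetric, (b) follows.
\end{proof}

We now build the second tower. Start with a one-point set $L_0$, the uniform product measure,
$N(Q)=Q$, and $W_0=\{1\}\times L_0$. At each moment the marginal on some finite set is frozen,
initially the marginal on $W_0$.

At stage $n$ we have a thin process on $\Gamma\times L_{n-1}$. Let $V$ be a finite set containing the
frozen set and $\{1,g_1,\dots,g_n\}\times L_{n-1}$. The set
$$F=(T(V)\cap\Delta)\cup\{1,g_1,\dots,g_n\}$$
is finite. Choose a finite set $L'$ with $|F|^22^{-|L'|}<2^{-n}$, put $L_n=L_{n-1}\sqcup L'$, and
adjoin independent uniform bits indexed by $\Gamma\times L'$. This is again a thin process, with
$N(Q\sqcup Q')=N(Q)\sqcup Q'$ for $Q'\subseteq\Gamma\times L'$. Put $W_n=V\cup(F\times L')$, and freeze it.

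The new bits give each $g\in\Gamma$ a label in $\{0,1\}^{L'}$. For each injective map
$p:F\to\{0,1\}^{L'}$, let $A_p$ be the event that the labels on $F$ are given by $p$. These events form
$\cA_n$, and (ii) holds. If $s=ff'^{-1}$ with $f\neq f'$ in $F$, then the label at $f$ is $p(f)$ on
$A_p$ and $p(f')$ on $sA_p$. So $A_p\cap sA_p=\emptyset$. Since $T(W_n)=T(V)\cup FF^{-1}$, every pair
$(A_p,W_n)$ is admissible. It also follows that $g_1,\dots,g_n$ have no fixed points in
$\bigcup\cA_n$, which will give (i). If $\Delta=\emptyset$, then $(\Omega,W_n)$ is admissible too.

The kernels on these admissible pairs form a subset of a finite-dimensional space, determined by the
frozen marginal on $W_n$. Fix a dense sequence $(\psi_{n,j})_j$ in it. To finish stage $n$, apply Lemma
\ref{GlueP} in turn to each $\psi_{m,j}$ with $m,j\leq n$. Each time let $W'$ be the frozen set, and
afterwards freeze $W'\cup tW'$. By \ref{GlueP}(b), all the pairs introduced so far stay admissible.

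Let $L=\bigcup L_n$. Every finite marginal is eventually frozen, so we obtain an invariant measure $\mu$
on $\{0,1\}^{\Gamma\times L}$. For each $m,j$ and all large $n$, \ref{GlueP}(a) provides a $t_n$ such
that $\kappa(t_n)$ and $P+\Psi_{m,j}$ have the same compression to the functions depending on $W_n$.
Hence $\kappa(t_n)\to P+\Psi_{m,j}$ weakly. This gives (iii), and (iii$'$) in the strict case. By Section
\ref{Outline}, Theorem \ref{General} is proved.

\section{Linear Groups}\label{Linear}

Free elements will come from projective ping-pong \cite{Tits}. Adding players one at a time, while
keeping room for more, goes back to \cite{MS}; see \cite{GLY} for a recent relative version. Our thin
sets need not be subgroups, and we control their size with a stationary measure.

Let $V$ be a vector space of finite dimension at least $2$ over a local field $k$, with a nondegenerate
symmetric or skew-symmetric bilinear form $B$. Let $\Gamma$ act linearly on $V$, not necessarily
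faithfully, preserving $B$ up to scalars. Assume the action is {\em strongly irreducible} (irreducible
for every subgroup of finite index) and {\em proximal} (some element has a simple eigenvalue of
strictly largest absolute value).

Use a Euclidean norm on $V$ if $k$ is archimedean and a supremum norm otherwise, and the induced norm on
$\wedge^2V$. For $x=[v]$, $y=[w]$ in $\PP(V)$ and $0\neq M\in\End V$, put
$$d(x,y)=\frac{|v\wedge w|}{|v||w|},\qquad\delta(x,y)=\frac{|B(v,w)|}{|v||w|},\qquad
\gamma(M)=\frac{\|\wedge^2M\|}{\|M\|^2}.$$
Then $d\leq1$ is a metric, $\delta$ is Lipschitz in each variable, and $\gamma\leq1$ vanishes exactly on
the operators of rank one. These are the operators $v\otimes w:u\mapsto B(u,w)v$. The adjoint of
$v\otimes w$ with respect to $B$ is $\pm w\otimes v$, and the adjoint of $g\in\Gamma$ is a scalar
multiple of $g^{-1}$. In particular $\gamma(g^{-1})/\gamma(g)$ is bounded.

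Fix a probability measure on $\Gamma$ with full support and a finite exponential moment. It has a unique
stationary probability measure $\nu$ on $\PP(V)$ \cite[Proposition 4.7]{BQ}. By Guivarc'h's regularity
theorem, in the form \cite[Theorem 14.1]{BQ}, there are $\alpha,C_0>0$ with
\begin{equation}\label{holder}
\nu\{x:\delta(x,y)\leq r\}\leq C_0r^\alpha\qquad(y\in\PP(V),\ r>0).
\end{equation}
Thus hyperplanes are null. The measure $\nu$ is quasi-invariant. By uniqueness, its support $\Lambda$
is contained in every nonempty closed invariant set.

\begin{Prop}\label{LinThin}
If $\Gamma$ is ICC, it has a thin structure with
$$\Delta=\{s\neq1:B(sv,v)=0\mbox{ for all }[v]\in\Lambda\}.$$
\end{Prop}

\begin{proof}
Suppose $S\subseteq\Gamma$ satisfies $\sum_{s\in S}\gamma(s)^\alpha<\infty$. Then every limit in
$\PP(\End V)$ of a sequence of distinct elements of $S\cup S^{-1}$ has rank one. Let
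$\partial S\subseteq\PP(V)$ be the set of images of these limits, and put
$$Z(S)=\{x:\delta(x,y)=0\mbox{ for some }y\in\partial S\}.$$
Both sets are compact. Call $S$ thin if in addition $\nu(Z(S))=0$. The closure properties are clear,
using $Z(gSh)\subseteq gZ(S)\cup h^{-1}Z(S)$ for translations.

No operator $M$ of rank one has $B(Mv,v)=0$ for all $[v]\in\Lambda$, because two hyperplanes cannot
cover $\Lambda$. By compactness, $\gamma\geq\gamma_0>0$ on $\Delta\cup\{1\}$. So thin sets have finite
intersection with $\Delta$. Now fix a thin symmetric set $S\ni1$.

\smallskip\noindent{\em Three generic points.}
If $s\notin\Delta\cup\{1\}$, the zero set of $q(v)=B(sv,v)$ is nowhere dense in $\Lambda$. Otherwise, by
minimality of $\Lambda$, its interior would contain the attracting point of a proximal element $g$.
For $[v]\in\Lambda$ outside the repelling hyperplane we would have $q(g^nv)=0$ for large $n$. Since
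$g\otimes g$ is invertible, the Cayley--Hamilton theorem would give $q(v)=0$. Such points are dense in
$\Lambda$, so $s\in\Delta$, a contradiction.

For $i,j\in\{0,+,-\}$, put $S_{ij}=S$ if $i\neq j$ and $S_{ii}=S\setminus(\Delta\cup\{1\})$. Closed null
sets are nowhere dense in $\Lambda$. So Baire's theorem gives points $x_i=[v_i]\in\Lambda\setminus Z(S)$,
with $|v_i|=1$, such that
$$x_+\notin\Gamma x_-,\qquad B(sv_i,v_j)\neq0\quad(s\in S_{ij}).$$
If $[a\otimes b]$ is a limit of distinct elements of $S$, then $[a],[b]\in\partial S$, so
$B((a\otimes b)v_i,v_j)\neq0$ as well. By compactness there are closed neighborhoods $U_i$ of $x_i$ in
$\PP(V)$ and $c>0$ with
\begin{equation}\label{transv}
|B(sv,v_j)|\geq c\|s\||v|\qquad([v]\in U_i,\ s\in S_{ij}).
\end{equation}
Taking $j\neq i$ and decreasing $c$, we also have $|sv|\geq c\|s\||v|$ for all $s\in S$ and
$[v]\in U_0\cup U_+\cup U_-$.

\smallskip\noindent{\em Estimates for words.}
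Let $O$ be a small open neighborhood of $[v_+\otimes v_-]$ in $\PP(\End V)$, and let $t\in\Gamma$ have
$[t]\in O$. Then $[t^\eps]$ is close to $[v_\eps\otimes v_{-\eps}]$. By (\ref{transv}),
$$[t^\eps sv]\in U_\eps,\qquad|t^\eps sv|\geq c'\|t^\eps\|\|s\||v|
\qquad([v]\in U_i,\ s\in S_{i,-\eps}),$$
with $c'>0$ independent of $t$. In a word $w=s_0t^{\eps_1}\cdots t^{\eps_n}s_n$ we have
$s_l\in S_{\eps_{l+1},-\eps_l}$ for $0<l<n$. So if $s_n\in S_{i,-\eps_n}$, which is always true for
$i=0$, we can apply these estimates from right to left to any $[v]\in U_i$. Since $\|\wedge^2\cdot\|$
is submultiplicative, we get
\begin{equation}\label{rho}
\gamma(w)\leq\rho(w),\quad\diam(wU_i)\leq\rho(w),\quad\mbox{where }\
\rho(w)=C^{n+1}\gamma(t)^n\prod_{l=0}^n\gamma(s_l).
\end{equation}
Here $C\geq1$ is independent of $t$. Shrinking $O$ makes $\gamma(t)$ as small as we like, so we may
assume that
$$\sum_w\rho(w)^\alpha<\gamma_0^\alpha\quad\mbox{and}\quad C^3\gamma(t)<1 ,$$
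the sum being over all words. This gives (F1), (F2), and $\sum_{g\in S[t]}\gamma(g)^\alpha<\infty$.

\smallskip\noindent{\em The set $S[t]$ is thin.}
Let $y\in\partial(S[t])\setminus\partial S$. Then $y$ is the image of a limit $[M]$ of values of distinct
words $w_j$. Choose $x\in U_0$ outside the kernel of $M$, so that $y=\lim w_jx$. Read the words from the
left, passing to a subsequence at each letter. There are two possibilities.

In the first, $w_j=us^{(j)}r_j$ with a fixed initial segment $u$ and distinct letters $s^{(j)}\in S$.
The points $r_jx$ lie in $U_0\cup U_+\cup U_-$, where $|sv|\geq c\|s\||v|$. It follows that
$y\in u\,\partial S$.

In the second, the words converge letter by letter to an infinite word. Then (\ref{rho}) gives
$d(y,wx_\eps)\leq\rho(w)$ for infinitely many pairs $(w,\eps)$.

Hence, for a constant $C'$, a point $z\in Z(S[t])$ lies either in $\Gamma Z(S)$ or in infinitely many of
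the sets $\{z:\delta(z,wx_\eps)\leq C'\rho(w)\}$. By (\ref{holder}) and the Borel--Cantelli lemma,
$Z(S[t])$ is null.

\smallskip\noindent{\em The choice of $t$.}
Suppose a word has value $t$. By (\ref{rho}) it has $n=1$, and $s_0,s_1$ lie in the finite set
$\{s\in S:\gamma(s)\geq C^{-2}\}$. Since $s_0x_-\neq x_+$, the equations $s_0t^{-1}s_1=t$ are excluded by
shrinking $O$. For $(s_0,s_1)\neq(1,1)$, the solutions of $s_0ts_1=t$ lie in one coset of the centralizer
of a nontrivial element. Since $\Gamma$ is ICC, (F3) thus holds provided $t$ avoids finitely many cosets
of subgroups of infinite index. It remains to show that these cosets do not cover
$\Gamma_O=\{t:[t]\in O\}$.

The pairs $([a],[b])$ for which $[a\otimes b]$ lies in the closure of the image of $\Gamma$ form a
nonempty closed $(\Gamma\times\Gamma)$-invariant set. It therefore contains $\Lambda\times\Lambda$. Given
$M\neq0$, choose $[a],[b]\in\Lambda$ with $B(Mb,a)\neq0$. Then $(v_+\otimes a)M(b\otimes v_-)$ is a nonzero
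multiple of $v_+\otimes v_-$, so $[gMh]\in O$ for some $g,h\in\Gamma$. By compactness of $\PP(\End V)$,
finitely many two-sided translates of $\Gamma_O$ cover $\Gamma$. But a group is not a finite union of
cosets of subgroups of infinite index \cite{Neumann}. So the required $t$ exists.
\end{proof}

The next lemma is the usual passage to an exterior power (cf.\ \cite[Chapter 4]{BQ}). We need to keep
track of the form.

\begin{Lem}\label{Prox}
Let $\Gamma$ act strongly irreducibly on a finite-dimensional $k$-space $V_0$, preserving a
nondegenerate symmetric or skew-symmetric form $B_0$ up to scalars, with unbounded image in $PGL(V_0)$.
Then $\Gamma$ has a representation $(V,B)$ as above such that, for each $s$ in the set $\Delta$ of
\ref{LinThin}, $B_0(sv,v)$ vanishes on a nonempty $\Gamma$-invariant subset of $\PP(V_0)$.
\end{Lem}

\begin{proof}
Let $\cG$ be the closure in $\End V_0$ of the scalar multiples of elements of $\Gamma$. It is a semigroup
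closed under adjoints, and by unboundedness its least nonzero rank $r$ is smaller than $\dim V_0$. Let
$\cW$ be the compact set of images of its elements of rank $r$. If $p,q$ are such elements, $p^*q$ has
rank $0$ or $r$. So the pairing between any two members of $\cW$ is zero or perfect. Also $p^*p$ is
scalar and singular, so the members of $\cW$ are isotropic. By irreducibility, each of them pairs
perfectly with one of its translates.

Let $V$ be the span of the lines $\wedge^rW$, $W\in\cW$, modulo the radical of $\wedge^rB_0$ on this
span, and let $B$ be the induced form. Each $W$ gives a nonzero isotropic line $\ell_W\subseteq V$, so
$\dim V\geq2$. An element $p\in\cG$ of rank $r$ induces a multiple of $w\otimes w'$, where $w$ and $w'$
span the lines belonging to the images of $p$ and $p^*$.

Let $\Gamma_0$ be a normal subgroup of finite index, with semigroup $\cG_0$. Finitely many translates of
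$\cG_0$ cover $\cG$, so every $W\in\cW$ is the image of an element of $\cG_0$. Let $U\neq0$ be a
$\Gamma_0$-invariant subspace of $V$; it is also $\cG_0$-invariant. Some line $\ell_{W'}$ pairs
nontrivially with $U$, so $U$ contains some $\ell_W$. Given $W''\in\cW$, take $q\in\cG_0$ with image $W''$
and $g\in\Gamma_0$ with $qgW\neq0$. Minimality of $r$ gives $qgW=W''$, so $\ell_{W''}\subseteq U$. Thus
$U=V$, and $V$ is strongly irreducible. For a suitable $g$, the operator $g(w\otimes w')$ is not
nilpotent, and the elements of $\Gamma$ projectively close to it are proximal.

The lines $\ell_W$ form a closed invariant set, which therefore contains $\Lambda$. If $s\in\Delta$ and
$\ell_W\in\Lambda$, the pairing between $sW$ and $W$ is not perfect, so it is zero. The union of these
$\PP(W)$ is the required set.
\end{proof}

\begin{Prop}\label{LinA}
An ICC group $\Gamma$ as in Theorem \ref{ThmA} has a thin structure.
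\end{Prop}

\begin{proof}
Let $G$ be the Zariski closure of the linear quotient over an algebraically closed field, and $H\neq1$
the adjoint semisimple quotient of $G^\circ$. Conjugation maps $\Gamma$ onto a finitely generated group
$\Gamma_1\subseteq\Aut H$, and $\Gamma_1\cap H$ is Zariski dense in $H$. Let $V_0$ be a representation of
$\Aut H$ which is nontrivial, irreducible and self-dual for $H$. One may take the simple module whose
highest weight is the sum of the positive roots, letting the diagram automorphisms fix a highest weight
vector. The $H$-invariant form $B_0$ is unique up to scalars. So it is symmetric or skew-symmetric, and
$\Gamma$ preserves it up to scalars. The action of $\Gamma$ is strongly irreducible over every extension
field.

We now argue as in \cite{Tits}. The matrices of $\Gamma_1$ and $B_0$ have entries in a finitely generated
field, over which only finitely many roots of unity have degree at most $\dim V_0$. The trace is
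nonconstant on $H$, so it takes infinitely many values on $\Gamma_1\cap H$. Hence some element of
$\Gamma_1\cap H$ has an eigenvalue $\lambda$ which is not a root of unity. By \cite[Lemma 4.1]{Tits}, a
finitely generated field containing such a $\lambda$ embeds in a local field $k$ with $|\lambda|\neq1$.
Our element has determinant $1$, so $\Gamma$ is unbounded in $PGL(V_0)$ over $k$. Apply \ref{Prox} and
\ref{LinThin}.
\end{proof}

To obtain strict structures we must exclude exceptional elements. These are closely related to the small
elements in Tomanov's work on mixed identities \cite{Tomanov}. We give a direct proof of the fact we need.

\begin{Lem}\label{Small}
Let $\g$ be a simple Lie algebra over an algebraically closed field of characteristic zero, $B$ its
Killing form, and $\cO$ the adjoint orbit of the long root vectors. Suppose $s\in\Aut\g$ satisfies
$B(sX,X)=0$ for all $X\in\cO$. Then $s$ has finite order. If $s$ is inner and $\g$ has type $A$, $D$ or
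$E$, then $s=1$.
\end{Lem}

\begin{proof}
Call such automorphisms small. They form a closed set, invariant under conjugation. We use that $\cO$ is
a cone whose closure is $\cO\cup\{0\}$, and that it lies in every nonzero closed invariant cone, in
particular in the closure of every nonzero nilpotent orbit.

First let $s$ be small and semisimple. Suppose $X\in\cO$ and $sX=\lambda X$. By the graded
Jacobson--Morozov theorem there is an $\mathfrak{sl}_2$-triple $(X,H,Y)$ with $sH=H$ and
$sY=\lambda^{-1}Y$. The element $X'=X+H-Y$ is conjugate to $X$, so
$$0=B(sX',X')=(2-\lambda-\lambda^{-1})B(X,Y).$$
As $B(X,Y)\neq0$, we get $\lambda=1$. Thus $s$ fixes each of its eigenvectors in $\cO$.

Let $\chi$ be a nontrivial cocharacter of the adjoint group commuting with $s$. Then $s$ preserves the
parabolic subgroup defined by $\chi$, and hence a Borel subgroup of it \cite[Theorem 7.2]{Steinberg}. The
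highest root line of this Borel subgroup is $s$-invariant and has positive $\chi$-weight. So
\begin{equation}\label{fixed}
s\mbox{ fixes an element of }\cO\mbox{ of positive }\chi\mbox{-weight}.
\end{equation}
If $s$ had infinite order, we could take $\chi$ with values in the Zariski closure of $\langle s\rangle$,
contradicting (\ref{fixed}). In the inner simply laced case, $s$ lies in a maximal torus and every root
vector is an eigenvector in $\cO$, so $s=1$.

It remains to show that a small automorphism is semisimple. Write its Jordan decomposition as
$s\exp(\ad X_0)$, with $s$ semisimple and $X_0$ nilpotent in the reductive algebra $\z=\g^s$. Suppose $X_0$
has a nonzero component in a simple ideal $\z_1$ of $\z$, and let $\cO_1$ be the orbit of long root
vectors of $\z_1$. Conjugating by the centralizer of $s$ and taking closures, we see that $s$ is small,
and that $s\exp(\ad X)$ is small for $X\in\cO_1$. By (\ref{fixed}), applied to a cocharacter belonging
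to $\z_1$, the orbit $\cO$ meets $\z_1$. Hence $\cO_1\subseteq\cO$. Take a triple $(X,H,Y)$ in $\z_1$
with $X,Y\in\cO_1$. Then
$$B(s\exp(\ad X)Y,Y)=B(Y+H-X,Y)=-B(X,Y)\neq0,$$
a contradiction.
\end{proof}

\begin{Prop}\label{LinB}
If $\Gamma$ is as in \ref{ThmB}{\rm(c)}, or is as in \ref{ThmB}{\rm(b)} and satisfies {\rm(1)}, then
$\Gamma$ has a strict thin structure.
\end{Prop}

\begin{proof}
Consider case (b). By (1), no subgroup of finite index has a nontrivial solvable normal subgroup. In
particular $\Gamma$ is ICC and not virtually solvable. Take $H=\prod H_i$ as in the proof of \ref{LinA},
with the $H_i$ simple. The kernel of $\Gamma\to\Aut H$ meets $G^\circ$ in a solvable normal subgroup, so it
is finite, hence trivial. By (1), any two nontrivial normal subgroups of $\Gamma\cap H$ intersect
nontrivially. Therefore $\Gamma\cap H$ projects injectively to some $H_i$. Discard the factors outside the
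$\Gamma$-orbit of this one. Since $\Gamma$ is torsion-free, a nontrivial element of $\Gamma$ which preserves
one of the remaining factors acts on it with infinite order. In case (c), let $H$ be the given simple
group; $\Gamma$ is ICC because $H$ has trivial center.

In both cases, run the proof of \ref{LinA} with $V_0=\bigotimes\g_i$, where $\g_i$ is the Lie algebra of
$H_i$, and with $B_0$ the tensor product of the Killing forms $B_i$. Suppose $s\in\Delta$. By \ref{Prox}
and Zariski density, $B_0(sv,v)$ vanishes on a nonempty closed $H$-invariant subvariety of $\PP(V_0)$,
over an algebraic closure of $k$. By Borel's fixed point theorem it vanishes at all
$v=\bigotimes X_i$ with $X_i$ in the orbit of long root vectors of $\g_i$. Thus
$$\prod_iB_{s(i)}(sX_i,X_{s(i)})=0$$
identically, where $s\g_i=\g_{s(i)}$. The product of the orbits is irreducible, so one factor vanishes
identically. Each orbit spans its Lie algebra, so this factor has $s(i)=i$. In either case this
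contradicts Lemma \ref{Small}. Hence $\Delta=\emptyset$.
\end{proof}

\section{Acylindrically Hyperbolic Groups}\label{Hyp}

\begin{Prop}\label{HypThin}
A countable acylindrically hyperbolic group with no nontrivial finite normal subgroup has a strict thin
structure.
\end{Prop}

\begin{proof}
By \cite[Theorem 1.2]{Osin} and \cite[Theorem 2.24]{DGO}, $\Gamma$ has a hyperbolically embedded free
subgroup $H=F(a,b)$. We use only the following consequence \cite[Proposition 4.14]{DGO}. There are a
Cayley graph of $\Gamma$, with an alphabet of the form $\mathcal X\sqcup H$, and a finite set
$B\subseteq H$ with this property. If a geodesic polygon has at most five sides, one side is an edge with
label $h\in H$, and no other edge of the polygon lies within the same left coset of $H$, then $h\in B$.

For $h\in H$, let $\hgt(h)$ be the largest $n$ such that $a^n$ or $a^{-n}$ occurs in the reduced form of
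$h$. This function is symmetric and subadditive. Choose nearest point maps $p_Y:\Gamma\to Y$ for the left
cosets $Y$ of $H$, with $p_{gY}(gx)=gp_Y(x)$, and put
$$D_Y(x,y)=p_Y(x)^{-1}p_Y(y)\in H,\qquad d_Y(x,y)=\hgt(D_Y(x,y)).$$
Each $d_Y$ is a pseudometric. Let $m_0\geq1$ bound $\hgt$ on $B$. If $x$ and $y$ are connected by a
concatenation of at most two geodesics which avoids $Y$, the polygon property gives $d_Y(x,y)\leq m_0$.
This has two consequences, familiar from \cite{BBF}:
\begin{enumerate}
\item[(A)] For given $x,y$, we have $d_Y(x,y)\leq m_0$ for all but finitely many $Y$.
\item[(B)] If $Y\neq Y'$, $y\in Y$ and $y'\in Y'$, then $\min\{d_Y(x,y'),d_{Y'}(x,y)\}\leq m_0$ for all $x$.
\end{enumerate}
For (B), take a shortest path from $x$ to $Y\cup Y'$ and continue by at most one edge to $y$ or $y'$.

By (A), $\|g\|=\sup_Yd_Y(1,g)$ is finite. It is symmetric and subadditive. Call a set thin if
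$\|\cdot\|$ is bounded on it. Let $S\ni1$ be symmetric and bounded by $m\geq m_0$, and put
$$t=a^{10m}ba^{10m}.$$

Split a word at its interior letters which are not in $H$, writing it as
$$w=\sigma_0h_1\sigma_1\cdots h_k\sigma_k,\qquad\sigma_j\in S,\quad
\sigma_1,\dots,\sigma_{k-1}\notin H .$$
Each $h_j\in H$ is a product of factors $t^{\pm1}$ separated by letters $u\in S\cap H$, which have
$\hgt(u)\leq m$. By the definition of a word, each resulting segment $a^{\pm10m}ua^{\pm10m}$ reduces to a
nonempty word beginning and ending with $a^{\pm1}$. So the middle letters $b^{\pm1}$ of all the factors
$t^{\pm1}$ survive in the reduced form of $h_j$, and $10m\leq\hgt(h_j)\leq21m$. These letters still
survive if $h_j$ is multiplied on each side by an element of height at most $2m$.

Put $y_j=\sigma_0h_1\cdots\sigma_{j-1}$, $z_j=y_jh_j$ and $Y_j=y_jH$ for $1\leq j\leq k$, and let $z_0=1$,
$y_{k+1}=w$. Consecutive cosets $Y_j$ are distinct, and $d_Y(z_j,y_{j+1})\leq m$ for all $Y$. We claim that
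\begin{equation}\label{ends}
d_{Y_j}(1,y_j)\leq2m,\qquad d_{Y_j}(z_j,w)\leq2m .
\end{equation}
The first inequality holds for $j=1$. If it holds for some $j<k$, then $d_{Y_j}(1,y_{j+1})\geq7m$. So
$d_{Y_{j+1}}(1,z_j)\leq m$ by (B), and it holds for $j+1$. The second inequality is symmetric. Thus
$$6m\leq d_{Y_j}(1,w)\leq25m .$$
In particular $w\neq1$. This is (F1), and (F3) follows by \ref{Rems}(ii).

For (F2), fix the value $w$. A word with this value is determined by its list of pairs $(g,\eps)$, where
$g$ is the value of the part preceding a factor $t^\eps$. These pairs are distinct by (F1). By (A), there
are finitely many possibilities for $Y=gH$. By (\ref{ends}) and the survival of the middle letters,
$D_Y(1,g)a^{10m\eps}$ is an initial segment of the reduced form of $D_Y(1,w)$. This leaves finitely many
possibilities for $g$, and (F2) follows.

Finally, let $Y$ be a coset other than the $Y_j$, and let $y\in Y$. For each $j$, one of $d_{Y_j}(1,y)$ and
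$d_{Y_j}(w,y)$ exceeds $m$. By (B), either $d_Y(1,z_j)\leq m$ or $d_Y(y_j,w)\leq m$. Take the largest
$j\in\{0,\dots,k\}$ with $d_Y(1,z_j)\leq m$. Then $d_Y(y_{j+1},w)\leq m$, so $d_Y(1,w)\leq3m$. Hence
$\|\cdot\|\leq25m$ on $S[t]$.
\end{proof}

\section{Necessary Conditions}

We finish with the converse implications, which are elementary. The following observation, together with
\ref{LinA} and \ref{General}, completes the proof of Theorem \ref{ThmA}.

\begin{Prop}
A countable group with a faithful irreducible action is ICC.
\end{Prop}

\begin{proof}
Suppose $g\neq1$ has a finite conjugacy class. The centralizer $\Gamma_0$ of this class is normal of
finite index. So the restriction of $\kappa$ to $\Gamma_0$ is a finite sum of irreducible representations,
and its commutant is finite-dimensional. Thus $\kappa(g)$ has finite spectrum. The eigenvalues of a
Koopman operator are closed under taking powers, so $g$ has finite order. By Dietzmann's lemma, the
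conjugates of $g$ generate a finite normal subgroup $K$. The $K$-invariant vectors in $L^2_0$ form a
$\Gamma$-invariant subspace. It is nonzero because $\mu$ is nonatomic, and proper because the action is
faithful. This contradicts irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB} and Corollary \ref{CorC}]
Condition (1) excludes nontrivial finite normal subgroups, since such a subgroup commutes with its
centralizer, which has finite index. So under (1), and always in case (c), Propositions \ref{HypThin} and
\ref{LinB} give a strict thin structure. Then (2) holds by \ref{Rems}(ii), so the center is trivial, and
(4) and (5) hold by Theorem \ref{General}. Clearly (4) implies (3).

Conversely, let $A$ and $B$ be nontrivial commuting normal subgroups of a subgroup $\Gamma_0$ of finite
index. Choose nontrivial $a\in A$, $b\in B$, and $n\geq1$ with $x^n\in\Gamma_0$ for all $x\in\Gamma$. Then
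$[x^nax^{-n},b]$ is a mixed identity, so (2) fails. For (3) and (5) we use a standard argument
(cf.\ \cite[Section 2]{FLMM}). Both $\Aut(X,\mu)$ and $U(\ell^2)$ are connected, so if $\Gamma$ is dense in
one of them, so is $\Gamma_0$. The first group is simple \cite{Fathi}, and the proper closed normal
subgroups of the second consist of scalars \cite{Kadison}. Under (3) or (5), both $A$ and $B$ would
therefore be dense, which is impossible as they commute.

The groups $PSL_n(\Z)$ fall under (c). A torsion-free lattice as in \ref{CorC} falls under (b). It
satisfies (1) because, by Borel's density theorem, every nontrivial normal subgroup of a subgroup of
finite index is Zariski dense in the ambient real group.
\end{proof}

\begin{rem}
Torsion matters in Theorem \ref{ThmB}. The group $\Gamma=PSp_4(\Z)$ satisfies (1), and its torsion-free
subgroups of finite index embed densely in both Polish groups. But $\Gamma$ itself embeds densely in
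neither.

Indeed, write the symplectic space $(\Z^4,\omega)$ as an orthogonal sum of two planes, and let $h$ act as
$1$ on one and $-1$ on the other. Then $\omega(v,hv)=0$ for all $v$. So if $\tau$ is a transvection, every
conjugate $u$ of $\tau$ commutes with $huh$. Under a dense embedding, this would hold for all conjugates of
$\tau$ in the ambient group.

In $\Aut(X,\mu)$, choose sets $C_0,\dots,C_4$ of equal small positive measure, with the ten sets $C_i,hC_i$
disjoint. Some conjugate $u$ of $\tau$ maps $hC_0,hC_1,C_0,hC_3$ onto $C_1,C_2,C_3,C_4$ respectively. Then
$uhuhC_0=C_2$, whereas $huhuC_0=hC_4$.

In $U(\ell^2)$, neither $h$ nor $\tau$ is scalar. Choose a unit vector $v$ with $hv=cv+v'$, where $c\neq0$ and
$0\neq v'\perp v$. Some conjugate of $\tau$ has a spectral projection $q$ with $qv=v$ and $qv'=0$. The range of
$hqh$ contains $hv$ but not $qhv=cv$, so $q$ and $hqh$ do not commute.
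\end{rem}

\end{document}
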